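\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\bF{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\bfx{\mathbf{x}}
\def\bfy{\mathbf{y}}
\def\bfz{\mathbf{z}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{On algebraic equations with restricted solution sets\\ over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
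In this paper, we ask which polynomial equations can always be solved when the variables are confined to arbitrary dense sets of residues. For absolutely irreducible equations in three variables, and for those defining a normal hypersurface in more variables, we give a complete answer. Modulo primes and prime powers, there are exactly two obstructions, both geometric. Modulo general integers without small prime factors, there is exactly one more, which is arithmetic. In the absence of these obstructions, we prove solvability over every finite commutative ring of large residue characteristics. The density threshold is a negative power of the size of the smallest residue field, and it is independent of the number and the structure of the local factors. This extends results of S\'ark\"ozy (2005, 2008) on special equations and of Tao (2015) on equations $P(x,y)=z$ over finite fields. As an example, for $m\neq 0,4$, the equation $x^2+y^2+z^2-xyz=m$ is solvable in dense sets modulo powers of large primes, and it has this property for general moduli if and only if $m-4$ is a square.
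\end{abstract}

\tableofcontents

\section{Introduction}
Let $n\geq 3$, let $F\in\bZ[x_1,\ldots,x_n]$ be an absolutely irreducible polynomial in which every variable occurs, and let $V$ be the hypersurface $F=0$. For a subset $A$ of a finite commutative ring $R$, we write $\delta_A:=|A|/|R|$. Given $A_1,\ldots,A_n\subset R$, we consider the equation
\begin{equation}\label{eq:main}
F(x_1,\ldots,x_n)=0,\qquad x_1\in A_1,\ \ldots,\ x_n\in A_n.
\end{equation}
We call $F$ \emph{robust modulo primes} if, for every $\delta>0$ and every sufficiently large prime $p$, equation \eqref{eq:main} has a solution for all subsets $A_j$ of $\bZ/p\bZ$ of density at least $\delta$. We call $F$ \emph{robust modulo all integers} if, for every $\delta>0$, there is $L$ such that the same holds in $\bZ/N\bZ$ for every $N$ with no prime factor below $L$. Small prime factors must be excluded, since the $A_j$ may be residue classes.

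The problem of equations with restricted solution sets can then be put in the following form.

\begin{question}\label{q1}
Which polynomials are robust modulo primes?
\end{question}

\begin{question}\label{q2}
Which polynomials are robust modulo all integers? How does the density threshold depend on $N$?
\end{question}

The study of such equations goes back to S\'ark\"ozy \cite{S1,S2}, who solved $x_1+x_2=x_3x_4$ and $x_1x_2+1=x_3x_4$ modulo $p$ when the product of the four densities is at least $C/p$. Gyarmati and S\'ark\"ozy \cite{GS}, and Csikv\'ari, Gyarmati, and S\'ark\"ozy \cite{CGS}, treated further families of equations over finite fields. The closest general result is due to Tao \cite[Theorem 3]{Tao}, following work of Bukh and Tsimerman \cite{BT}. He proved that $P(x,y)=z$ is solvable in dense subsets of a field of large characteristic, unless $P$ has additive or multiplicative structure, or becomes composite after $x$ and $y$ are replaced by functions on curves. He left open the classification for more variables.

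For composite moduli, the literature concerns particular equations and patterns. Pach \cite{Pach} studied colouring versions of S\'ark\"ozy's equations in $\bZ/N\bZ$, in response to a question from \cite{CGS}. Chow, Lim, and Mudgal \cite{CLM} considered generalised Fermat equations in dense variables over finite fields and rings. Polynomial patterns in finite rings were studied by Bergelson and Best \cite{BB}, and by Ackelsberg and Bergelson \cite{AB}. In the opposite direction, Kurlberg, Lagarias, and Pomerance \cite{KLP} used moduli with many prime factors to construct sets of density close to $1$ with no solution to $xy=z$.

The first aim of this paper is to answer Question \ref{q1} for all equations in three variables and for all normal hypersurfaces. The second aim is to answer Question \ref{q2} in the same generality. The difficulty in the second question is that the number of prime factors of $N$ is unbounded. A loss of $1+O(p^{-1/2})$, or even of $1+O(p^{-1})$, at each prime is therefore too large. This difficulty is real, and the two questions have different answers.

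\subsection{Results over finite fields and local rings}
We introduce two conditions on $F$.
\begin{enumerate}[label=(C\arabic*)]
\item For all irreducible $G_1,\ldots,G_n\in\bC[x,y]$ that are monic of positive degree in $y$, the variety
\[
V_G:=\{F(x_1,\ldots,x_n)=0,\ G_1(x_1,y_1)=\cdots=G_n(x_n,y_n)=0\}\subset\bA^{2n}
\]
is irreducible.
\item There are no rational functions $u_1,\ldots,u_n\in\bC(t)$, not all constant, such that $u_1(x_1)+\cdots+u_n(x_n)=0$ on $V$.
\end{enumerate}
For a finite commutative ring $R$, let $p(R)$ be the least prime dividing $|R|$, and let $q(R)$ be the size of the smallest residue field of $R$. Recall that $V$ is normal if and only if its singular locus has codimension at least two in $V$.

\begin{theorem}\label{thm:local}
Suppose that $n=3$ or that $V$ is normal. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $F$ is robust modulo primes.
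\item $F$ satisfies (C1) and (C2).
\item There is $C=C(F)$ such that, for every finite local ring $R$ with $p(R)\geq C$, equation \eqref{eq:main} has a solution whenever $\delta_{A_1}\cdots\delta_{A_n}\geq Cq(R)^{-1/32}$.
\end{enumerate}
\end{theorem}

Part (iii) covers finite fields, and it covers $\bZ/p^r\bZ$ uniformly in $r$. When $R$ is a field and $F=P(x,y)-z$, the implication (ii)$\Rightarrow$(iii) is essentially Tao's theorem, which has a better exponent.

\subsection{Results for arbitrary moduli}
The third condition concerns the individual fibres of the coordinate functions.
\begin{enumerate}[label=(C\arabic*),start=3]
\item For every $j$, every $a\in\overline{\bQ}$, and every $\sigma\in\Gal(\overline{\bQ}/\bQ(a))$, there are a number field $k\supset\bQ(a)$ fixed pointwise by $\sigma$, a smooth $k$-variety $W$, and a $k$-morphism $W\to V$ with the following property. The subscheme $\{x_j=a\}$ of $W$ is a smooth and geometrically irreducible divisor, on which every $x_i$ with $i\neq j$ is non-constant.
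\end{enumerate}
Informally, $x_j$ can be moved transversally through any value without forcing another variable to take a special value. Our main result is the following.

\begin{theorem}\label{thm:global}
Suppose that $n=3$ or that $V$ is normal. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $F$ is robust modulo all integers.
\item $F$ satisfies (C1), (C2), and (C3).
\item There is $C=C(F)$ such that, for every finite commutative ring $R$ with $p(R)\geq C$, equation \eqref{eq:main} has a solution whenever $\delta_{A_1}\cdots\delta_{A_n}\geq Cq(R)^{-1/32}$.
\end{enumerate}
\end{theorem}

For $R=\bZ/N\bZ$, the threshold depends only on the least prime factor of $N$. For $R=\bF_q^d$ with coordinatewise operations, it does not depend on $d$. When $V$ is smooth, the criterion takes a simpler form.

\begin{corollary}\label{cor:smooth}
Suppose that $V$ is smooth. Then $F$ is robust modulo all integers if and only if both of the following hold.
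\begin{enumerate}[label=(\alph*)]
\item $F$ divides no non-zero polynomial of the form $u_1(x_1)+\cdots+u_n(x_n)$ over $\bC$.
\item For every $j$, every $a\in\overline{\bQ}$, and every $\sigma\in\Gal(\overline{\bQ}/\bQ(a))$, the polynomial $F|_{x_j=a}$ has an absolutely irreducible factor of multiplicity one which is fixed by $\sigma$ up to a scalar and is not proportional to any $x_i-b$.
\end{enumerate}
\end{corollary}

Conditions (C3) and (b) are variants of the pseudo-split condition, which Loughran, Skorobogatov, and Smeets \cite{LSS} used to characterize surjectivity on $p$-adic points.

\begin{remark}
In both theorems, (ii)$\Rightarrow$(iii) holds without normality. Normality is used only to show that (C1) is necessary when $n\geq4$. We do not treat reducible $F$, and we do not claim that the exponent $1/32$ is optimal.
\end{remark}

\section{Notations and Lemmas}
The notation $X\ll Y$, or $X=O(Y)$, means that $|X|\leq CY$, and $X\asymp Y$ means that $X\ll Y\ll X$. Implied constants depend only on $F$ and on the implied constants in the hypotheses.

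The letter $\bF$ denotes a field with $q$ elements whose characteristic is sufficiently large in terms of these constants. If $R$ is a finite local ring with residue field $\bF$, a bar denotes reduction to $\bF$. A subset of $\bF^m$ is \emph{definable} if it is defined by a formula of length $O(1)$ in the language of rings, with parameters from $\bF$. Varieties over $\bF$ are given by $O(1)$ equations and inequations of degree $O(1)$. Norms of functions on $\bF^m$ refer to the uniform probability measure.

We write $K=\bC(V)$ and $F_i=\partial F/\partial x_i$. Any $n-1$ of the coordinates are algebraically independent in $K$. Since $V_G$ is finite and flat over $V$, condition (C1) is equivalent to the following statement: for all finite Galois extensions $L_j/\bC(x_j)$ inside $\overline K$,
\begin{equation}\label{eq:galois}
\Gal(KL_1\cdots L_n/K)=\prod_{j=1}^n\Gal(L_j/\bC(x_j)).
\end{equation}

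We first recall several known results.

\begin{lemma}[Hensel's lemma]\label{lem:hensel}
Let $R$ be a finite local ring, let $\Psi\colon W\to\bA^m_R$ be a smooth morphism, and let $\bar w\in W(\bF)$. If $w$ is uniformly distributed among the lifts of $\bar w$ to $W(R)$, then $\Psi(w)$ is uniformly distributed among the lifts of $\Psi(\bar w)$ to $R^m$.
\end{lemma}
\begin{proof}
Near $\bar w$, the components of $\Psi$ extend to an \'etale map to an affine space. An \'etale map induces a bijection on the lifts of a point.
\end{proof}

\begin{lemma}[Lang--Weil, \cite{LW}]\label{lem:LW}
A variety of dimension $d$ over $\bF$ has $O(q^d)$ rational points, and it has $q^d+O(q^{d-1/2})$ of them if it is geometrically irreducible. In particular, a smooth variety of pure dimension $d$ has either no rational points or $\asymp q^d$ of them.
\end{lemma}

The last assertion holds because a smooth rational point lies on only one geometric component, which must then be defined over $\bF$.

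\begin{lemma}[Kiefe \cite{Ki}; Chatzidakis, van den Dries, and Macintyre \cite{CDM}]\label{lem:CDM}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A definable subset of $\bF$ is a Boolean combination of $O(1)$ sets $\{x:\exists y\ G(x,y)=0\}$, where $G\in\bF[x,y]$ has degree $O(1)$.
\item Every non-empty member $X_t$ of a definable family satisfies $|X_t|=cq^d+O(q^{d-1/2})$, where $(d,c)$ lies in a finite subset of $\bZ_{\geq0}\times\bQ_{>0}$ depending only on the formula. The set of parameters $t$ with a given pair $(d,c)$ is definable.
\end{enumerate}
\end{lemma}

Thus a definable subset of $\bF$ has size either $O(1)$ or $\gg q$. We call a real function on a definable set \emph{tame} if it equals $s+O(q^{-1/2})$, where $s=O(1)$ takes $O(1)$ values and has definable level sets. Products of tame functions are tame, and so is the reciprocal of a tame function that is $\gg1$. If $g$ is tame and $\pi$ is a definable map with fibres of size $O(q^d)$, then $t\mapsto q^{-d}\sum_{\pi(b)=t}g(b)$ is tame by Lemma \ref{lem:CDM}(ii).

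\begin{lemma}[Algebraic regularity lemma, \cite{Tao}]\label{lem:reg}
Let $w$ be a tame function on $\bF\times\bF^3$. There are a partition of $\bF$ into $O(1)$ definable sets $Z_a$ and a decomposition $w=w_0+w_1$ such that $w_0=O(1)$, each function $w_0(\cdot,\bfz)$ is constant on each $Z_a$, and
\[
\big\|\bE_{t\in\bF}\,w_1(t,\cdot)\phi(t)\big\|_2\ll q^{-1/8}\|\phi\|_2\qquad\text{for all }\phi\colon\bF\to\mathbb R.
\]
\end{lemma}
\begin{proof}
For a definable set $E\subset\bF\times\bF^3$, Tao's lemma gives partitions of $\bF$ and $\bF^3$ into $O(1)$ definable sets with the following property. On each product of two parts there is $d\in[0,1]$ such that $|E\cap(X\times Y)|=d|X||Y|+O(q^{4-1/4})$ for all subsets $X,Y$ of those parts. Subtracting these densities from $1_E$ leaves a kernel of norm $O(q^{-1/4})$ from $L^\infty$ to $L^1$, and of norm $O(1)$ from $L^1$ to $L^\infty$. By interpolation, its norm on $L^2$ is $O(q^{-1/8})$. Apply this to the level sets of $s$ and take a common refinement.
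\end{proof}

The \emph{maximal correlation} $\rho(X,Y)$ of two random variables is the least $\rho\geq0$ such that $\|\bE[\phi(X)\mid Y]\|_2\leq\rho\|\phi(X)\|_2$ whenever $\bE\phi(X)=0$.

\begin{lemma}[Witsenhausen, \cite{Wi}]\label{lem:wits}
If the pairs $(X_\nu,Y_\nu)$ are independent, then $\rho\big((X_\nu)_\nu,(Y_\nu)_\nu\big)=\max_\nu\rho(X_\nu,Y_\nu)$.
\end{lemma}

The next two lemmas contain the consequences of (C1) and (C2) that we need.

\begin{lemma}\label{lem:indep}
Assume (C1). If $X_1,\ldots,X_n\subset\bF$ are definable, then
\[
|V(\bF)\cap(X_1\times\cdots\times X_n)|=q^{n-1}\big(\delta_{X_1}\cdots\delta_{X_n}+O(q^{-1/2})\big).
\]
\end{lemma}
\begin{proof}
Put $N_G(x)=\#\{y\in\bF:G(x,y)=0\}$. We claim that, outside $O(1)$ points, the indicator of a definable set $X\subset\bF$ is a linear combination of $O(1)$ functions $N_G$, with bounded coefficients, where each $G$ is absolutely irreducible, monic in $y$, and of bounded degree.

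Indeed, for any non-zero $G$ of bounded degree, $N_G$ is bounded outside $O(1)$ points, and there the indicator of $\{N_G\geq1\}$ is a fixed polynomial in $N_G$. By Lemma \ref{lem:CDM}(i), it remains to treat a product of such functions. This product counts the rational points above $x$ on a curve of bounded degree. We discard the vertical components. All but $O(1)$ of the remaining rational points lie on exactly one geometric component, which is defined over $\bF$. Since the characteristic is large, the primitive element theorem makes each such component birational, over the $x$-line, to a plane curve of the required form. This proves the claim.

Changing $1_{X_j}$ by a bounded amount at $O(1)$ points changes the count by $O(q^{n-2})$. By multilinearity, we may therefore replace each $1_{X_j}$ by a function $N_{G_j}$ as in the claim, which has mean $1+O(q^{-1/2})$. The count becomes $|V_G(\bF)|$. Irreducibility in bounded degree is a first order property of algebraically closed fields \cite{DS}. Hence (C1), restricted to $G_j$ of bounded degree, holds over $\overline{\bF}$ in large characteristic. Lemma \ref{lem:LW} now gives $|V_G(\bF)|=q^{n-1}(1+O(q^{-1/2}))$.
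\end{proof}

Assume (C1). By \eqref{eq:galois}, each $\bC(x_j)$ is algebraically closed in $K$, so the generic fibre of $x_j$ is geometrically irreducible. By the Bertini--Noether theorem, there is a non-zero $D\in\bZ[t]$ such that, in large characteristic, the variety $\{F=0,\ F_1\cdots F_n\neq0,\ x_j=t\}$ is non-empty and geometrically irreducible for every $j$ whenever $D(t)\neq0$. We put
\[
V^*:=V\cap\Big\{\prod_{i=1}^nF_i(\bfx)D(x_i)\neq0\Big\},\qquad \Sigma:=\{t\in\bF:D(t)=0\}.
\]
The projection of $V^*$ to any $n-1$ coordinates is \'etale. So, for $t\notin\Sigma$, $s\in\bF$, and $i\neq j$,
\begin{equation}\label{eq:fibres}
\#\{\bfx\in V^*(\bF):x_j=t\}=q^{n-2}(1+O(q^{-1/2})),\qquad
\#\{\bfx\in V^*(\bF):x_j=t,\ x_i=s\}\ll q^{n-3}.
\end{equation}

Given $j\neq l$, we write a point of $\bA^n$ as $(z,x,\bfy)$, where $z=x_j$, $x=x_l$, and $\bfy$ lists the other coordinates. Let $B_{j,l}$ be the variety of tuples $(x,x',\bfy,\bfy',z_1,z_2,z_3,z_4)$ such that
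\[
(z_1,x,\bfy),\quad(z_2,x',\bfy),\quad(z_3,x,\bfy'),\quad(z_4,x',\bfy')\ \in V^*.
\]
It is \'etale over the space $\bA^{2n-2}$ with coordinates $(x,x',\bfy,\bfy')$. Let $\Phi=(z_1,z_2,z_3,z_4)\colon B_{j,l}\to\bA^4$. The first half of the next proof is a derivative computation of the kind used by Elekes and R\'onyai \cite{ER} and by Raz, Sharir, and de Zeeuw \cite{RSZ}.

\begin{lemma}\label{lem:rank}
Assume (C1) and (C2). For each $j$ there are $l\neq j$ and a non-zero integer polynomial $\Delta(x,x',\bfy,\bfy')$ such that, away from finitely many primes, $\Phi$ is smooth on $B_{j,l}\cap\{\Delta\neq0\}$.
\end{lemma}
\begin{proof}
It is enough to find $l$ such that, over $\bC$, the map $\Phi$ has generic rank $4$ on every component of $B_{j,l}$. Suppose that there is no such $l$.

Fix $l\neq j$, and work near a point of a component on which the rank is less than $4$. There $z_1,\ldots,z_4$ are holomorphic functions of $(x,\bfy)$, $(x',\bfy)$, $(x,\bfy')$, $(x',\bfy')$ respectively, and none of their first partial derivatives vanishes. A non-trivial relation $\sum c_a\,dz_a=0$ reads
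\begin{align*}
c_1\nabla_{\bfy}z_1+c_2\nabla_{\bfy}z_2&=0,& c_3\nabla_{\bfy'}z_3+c_4\nabla_{\bfy'}z_4&=0,\\
c_1\partial_xz_1+c_3\partial_xz_3&=0,& c_2\partial_{x'}z_2+c_4\partial_{x'}z_4&=0.
\end{align*}
So all $c_a$ are non-zero. Let $i,m\notin\{j,l\}$. By the first relation, $F_i/F_m$ takes the same value at $(z_1,x,\bfy)$ and at $(z_2,x',\bfy)$, so it does not depend on $x$. If $r_a$ is the value of $F_i/F_l$ at the $a$-th point, the four relations give $r_1r_4=r_2r_3$. Fixing $x'$ and $\bfy'$, we see that $F_i/F_l$ is a function of $x$ times a function of $\bfy$.

Both statements amount to differential identities in $K$, with respect to the coordinates $(x_i)_{i\neq j}$. They therefore hold near any point of $V^*$, and they hold for all $l\neq j$. Now fix $l$. Near a chosen point, $F_i/F_l$ depends only on $x_i$ and $x_l$, and has the form $a_i(x_i)/b_i(x_l)$. As $F_i/F_m$ does not depend on $x_l$, we may take all $b_i$ equal to one function $a_l$. These functions are algebraic, since they arise from algebraic functions by fixing variables. From $\sum F_i\,dx_i=0$ we get
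\[
\sum_{i\neq j}a_i(x_i)\,dx_i=-a_j\,dx_j,\qquad a_j:=a_lF_j/F_l .
\]
The left side is closed, so $da_j\wedge dx_j=0$. Thus $a_j$ is an algebraic function of $x_j$. We have found non-zero algebraic functions $a_i(x_i)$, $1\leq i\leq n$, with $a_iF_m=a_mF_i$ for all $i,m$ and $\sum a_i\,dx_i=0$.

Let $L_i$ be a finite Galois extension of $\bC(x_i)$ containing $a_i$. By \eqref{eq:galois}, every element of $\Gal(L_i/\bC(x_i))$ extends to an automorphism fixing $K$ and all $a_m$ with $m\neq i$. It then fixes $a_i$ too. Hence $a_i\in\bC(x_i)$, and partial fractions give
\[
d\Big(\sum_iu_i(x_i)\Big)+\sum_{i,\beta}c_{i\beta}\frac{dx_i}{x_i-\beta}=0,\qquad u_i\in\bC(t),\quad c_{i\beta}\in\bC .
\]
If all $c_{i\beta}$ vanish, this contradicts (C2).

Otherwise, choose a $\bZ$-basis $e_1,\ldots,e_s$ of the group generated by the $c_{i\beta}$. The second sum is $\sum_k e_k\,dv_k/v_k$, where each $v_k$ is a non-trivial Laurent monomial in the $x_i-\beta$. Integration along a small loop around a prime divisor of a smooth projective model of $V$ gives $\sum_ke_k\operatorname{ord}(v_k)=0$. So $v_1$ has no zeros or poles, and is constant. Dividing its exponents by their greatest common divisor, we obtain $m_i\in\bC(t)$, not all squares, such that $\prod_i m_i(x_i)$ is a non-zero constant on $V$. By \eqref{eq:galois}, some automorphism over $K$ changes the sign of exactly one of the $\sqrt{m_i(x_i)}$. This is impossible, because their product lies in $\bC^\times$.
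\end{proof}

\section{A mixing theorem over products of local rings}
In this section, we assume (C1) and (C2). For a finite local ring $R$, let $\mu_R^*$ be the uniform measure on $V^*(R)$. We call a probability measure $\mu$ on $V(R)$ \emph{admissible} if a random point $\bfx$ with law $\mu$ has the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item $\mu=(1-\varepsilon)\mu_R^*+\varepsilon\mu'$ for a probability measure $\mu'$ and some $0\leq\varepsilon\ll q^{-1/2}$.
\item $\bP(x_j=t)=(1+O(q^{-1/2}))/|R|$ for all $j$ and all $t\in R$ with $\bar t\notin\Sigma$.
\item $\bP(\bar x_i=s\mid x_j=t)\ll1/q$ for all $i\neq j$, all $s\in\bF$, and all $t\in R$ with $\bP(x_j=t)>0$.
\end{enumerate}
By \eqref{eq:fibres} and Lemma \ref{lem:hensel}, the measure $\mu_R^*$ is admissible.

\begin{theorem}\label{thm:mixing}
Let $R=\prod_\nu R_\nu$ be a product of finite local rings with $p(R)$ sufficiently large. Let $\mu_\nu$ be an admissible measure on $V(R_\nu)$, and let $\bfx\in V(R)$ have law $\prod_\nu\mu_\nu$. Then, for all $f_1,\ldots,f_n\colon R\to[-1,1]$,
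\[
\bE\prod_{j=1}^nf_j(x_j)=\prod_{j=1}^n\bE f_j(x_j)+O\big(q(R)^{-1/32}\big).
\]
\end{theorem}

\paragraph{Sketch of ideas.}
In each local factor, we attach to each variable a label, which takes one of boundedly many values outside a small exceptional set. We show that $f_j$ may be replaced by its conditional expectation on the labels, and then that the labels of different variables are almost independent. The first step uses the map $\Phi$ and the regularity lemma, as in \cite{BT,Tao}. The passage from a local ring to its residue field is made by Hensel's lemma and by averaging over fibres, as in the work of Pham and Xue \cite{PX} on distance sets. Every local estimate is stated as a bound for a maximal correlation. By Lemma \ref{lem:wits}, the errors from different factors then do not accumulate. Exceptional events cannot be discarded, so we reveal the variable when they occur. This is related to the use of random restrictions in \cite{BKM}.

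Let $R$ be local. A \emph{labelling} of $R$ is given by a partition of $\bF$ into $O(1)$ definable sets $Z_a$, together with a set $\Sigma'\supset\Sigma$ of size $O(q^{1/2})$ which contains every $Z_a$ of bounded size. If $\bar t\in Z_a\setminus\Sigma'$, the label $\kappa(t)$ is the index $a$, and we call it \emph{regular}. If $\bar t\in\Sigma'$, the label $\kappa(t)$ is the ring element $t$ itself.

Fix $j$, take $l$ and $\Delta$ from Lemma \ref{lem:rank}, and let $\mu$ be admissible. We define a random \emph{box} $(x,x',\bfy,\bfy',z_1,\ldots,z_4)$ as follows. With probability $\varepsilon$, draw one point from $\mu'$ and let all four points of the box equal it. Otherwise, in the \emph{main case}:
\begin{itemize}
\item draw $(z_1,x,\bfy)$ from $\mu_R^*$;
\item let $(z_2,x')$ be a conditionally independent copy of $(z_1,x)$ given $\bfy$;
\item let $(\bfy',z_3,z_4)$ be a conditionally independent copy of $(\bfy,z_1,z_2)$ given $(x,x')$.
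\end{itemize}
Note that $(z_1,x,\bfy)$ has law $\mu$.

\begin{lemma}\label{lem:labels}
There are a labelling $\kappa_j$ of $R$ and a random variable $\xi$, which determines $\kappa_j(z_1)$, $z_2$, $z_3$, and $z_4$, such that $\rho(z_1,\xi)\ll q^{-1/8}$ conditionally on any value of $\kappa_j(z_1)$.
\end{lemma}

\begin{lemma}\label{lem:labelsindep}
Let $\kappa_1,\ldots,\kappa_n$ be labellings of $R$, and let $\bfx$ have an admissible law. Then, for every $j$,
\[
\rho\big(\kappa_j(x_j),(\kappa_i(x_i))_{i\neq j}\big)\ll q^{-1/4}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Write $q=q(R)$. Fix $j$ and sample independent boxes in the factors $R_\nu$. Let $\kappa_j$ and $\xi$ now denote the tuples of the objects given by Lemma \ref{lem:labels}. Let $\tilde f_j$ be the conditional expectation of $f_j$ on $\kappa_j$, with respect to the law of $x_j$, and put $h=f_j-\tilde f_j$. Then $|\tilde f_j|\leq1$ and $|h|\leq2$.

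Let $\zeta$ record the factors that are not in the main case, together with the points drawn in them. For functions $f$ and $g$ bounded by $1$, we apply the Cauchy--Schwarz inequality twice, conditioning first on $(\zeta,\bfy)$ and then on $(\zeta,x,x')$. This gives
\[
\big|\bE\,h(z_1)f(x)g(\bfy)\big|^4\leq\big(\bE\,h(z_1)h(z_2)f(x)f(x')\big)^2\leq\bE\prod_{a=1}^4h(z_a)\leq8\,\big\|\bE[h(z_1)\mid\xi]\big\|_2 .
\]
Conditionally on $\kappa_j(z_1)$, the factors remain independent and $h(z_1)$ has mean zero. By Lemmas \ref{lem:labels} and \ref{lem:wits}, the right side is $O(q^{-1/8})$. Hence replacing $f_j$ by $\tilde f_j$ changes $\bE\prod_if_i(x_i)$ by $O(q^{-1/32})$. We make this replacement for $j=1,\ldots,n$ in turn.

By Lemmas \ref{lem:labelsindep} and \ref{lem:wits}, for each $j$,
\[
\bE\prod_{i\geq j}\tilde f_i(x_i)=\bE\tilde f_j(x_j)\cdot\bE\prod_{i>j}\tilde f_i(x_i)+O(q^{-1/4}).
\]
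Since $\bE\tilde f_j(x_j)=\bE f_j(x_j)$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:labels}}
We first describe the box in the main case. Put $B=B_{j,l}$. Under $\mu_R^*$, once the reduction of $(z,x,\bfy)$ is given, the coordinates of $(x,\bfy)$ are independent and uniform in their residue classes, and they determine $z$. So, in both resampling steps, the law of the new residues depends only on the old residues, and the new coordinates $x'$ and $\bfy'$ are uniform in their classes. The box is therefore a uniformly random lift to $B(R)$ of a random point of $B(\bF)$. The law of this point is
\[
\beta=\frac{1}{|V^*(\bF)|\,N(\bfy)\,N(\bfy')\,S(x,x')}.
\]
Here $N(\bfy)$ is the number of points of $V^*(\bF)$ above $\bfy$, and $S(x,x')=\sum1/N(\bfy)$, the sum being over all $(\bfy,z_1,z_2)$ with $(z_1,x,\bfy),(z_2,x',\bfy)\in V^*(\bF)$.

The fibre of $V^*$ above $\bfy$ is a smooth curve. The sum defining $S$ runs over the rational points of a smooth variety of pure dimension $n-2$. By Lemmas \ref{lem:LW} and \ref{lem:CDM}, the functions $N/q$ and $S/q^{n-3}$ are tame and are $\asymp1$ on their supports. Thus $q^{2n-2}\beta$ is tame and $\asymp1$ on $B(\bF)$.

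For $t\in\bF$ and $\bfz\in\bF^3$, define
\[
w(t,\bfz):=q^4\,\beta\big(\{\Delta\neq0,\ \Phi=(t,\bfz)\}\big).
\]
The fibres of $\Phi$ on $\{\Delta\neq0\}$ are smooth of pure dimension $2n-6$. So $w$ is tame, its support is definable, and $w\asymp1$ on its support. Take the sets $Z_a$ and the decomposition $w=w_0+w_1$ from Lemma \ref{lem:reg}. Each set $\{t\in Z_a:w(t,\bfz)>0\}$ has size either $O(1)$ or $\gg q$. In the first case, we call the pair $(a,\bfz)$ \emph{thin}.

From now on, $\bfz=(z_2,z_3,z_4)\in R^3$. Let $\cE_0$ be the event that we are in the main case and that either $\Delta$ vanishes at the reduction of the box, or $\bar z_1\in Z_a$ with $(a,\bar\bfz)$ thin. Then $\bP(\cE_0)\ll1/q$. Let $\Sigma'$ be the union of $\Sigma$, the sets $Z_a$ of bounded size, and
\[
\{s\in\bF:\ \bP(\cE_0\cap\{\bar z_1=s\})>q^{-3/2}\}.
\]
Then $|\Sigma'|\ll q^{1/2}$, and we obtain a labelling $\kappa_j$.

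Let $\cE$ be the union of $\cE_0$ and the event that we are not in the main case. We claim that
\begin{equation}\label{eq:bad}
\bP(\cE\mid z_1=t)\ll q^{-1/2}\qquad(t\in R,\ \bar t\notin\Sigma').
\end{equation}
Indeed, the main case has conditional probability $1-O(q^{-1/2})$, by (M1) and by (M2) for both $\mu$ and $\mu_R^*$. In the main case, $\cE_0$ depends only on the reduction of the box, and given this reduction $z_1$ is uniform in its class. So $\bP(\cE_0\cap\{z_1=t\})\leq q^{-1/2}/|R|$, which proves \eqref{eq:bad}.

Let $\xi$ consist of $\kappa_j(z_1)$, $\bfz$, the indicator of $\cE$, and also $z_1$ if $\cE$ occurs. If $\kappa_j(z_1)$ is not regular, it determines $z_1$, and there is nothing to prove. So let $a$ be a regular label, and let $\phi\colon R\to\mathbb R$ be supported on $\kappa_j^{-1}(a)$ with $\bE\phi(z_1)=0$ and $\bE\phi(z_1)^2=1$. We must show that
\begin{equation}\label{eq:goal}
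\bE\big(\bE[\phi(z_1)\mid\xi]^2\big)\ll q^{-1/4}.
\end{equation}
By \eqref{eq:bad}, the event $\cE$ contributes $O(q^{-1/2})$.

Let $\bar\phi\colon\bF\to\mathbb R$ be the average of $\phi$ over residue classes. By (M2), we have $\|\bar\phi\|_2\ll1$ and $\bE_{t\in\bF}\bar\phi(t)\ll q^{-1/2}$. If $\bar t\in Z_a$ and $(a,\bar{\mathbf c})$ is not thin, then Lemma \ref{lem:hensel}, applied to $\Phi$, gives
\[
\bP\big(\{z_1=t,\ \bfz=\mathbf c\}\setminus\cE\big)=(1-\varepsilon)\,w(\bar t,\bar{\mathbf c})\,|R|^{-4}.
\]
Therefore the complement of $\cE$ contributes to \eqref{eq:goal} at most
\[
\frac1{q^3}\sum_{\substack{\mathbf c\in\bF^3\\ (a,\mathbf c)\text{ not thin}}}
\frac{\big(\bE_{t\in\bF}\,w(t,\mathbf c)\bar\phi(t)\big)^2}{\bE_{t\in\bF}\,w(t,\mathbf c)1_{Z_a\setminus\Sigma'}(t)} .
\]
Each denominator is $\gg1$, because $w\asymp1$ on its support and $|\Sigma'|\ll q^{1/2}$. Since $\bar\phi$ is supported on $Z_a$, where $w_0(\cdot,\mathbf c)$ is constant, the sum is
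\[
\ll\big(\bE_{t\in\bF}\bar\phi(t)\big)^2+q^{-1/4}\|\bar\phi\|_2^2\ll q^{-1/4}.
\]
This proves \eqref{eq:goal}. \qed

\subsection{Proof of Lemma \ref{lem:labelsindep}}
By (M1), the law of $\bar\bfx$ is within $O(q^{-1/2})$ of the uniform law on $V(\bF)$ in total variation. By (M3), each label is irregular with probability $O(q^{-1/2})$. Lemma \ref{lem:indep} then shows that, for regular labels $a_1,\ldots,a_n$,
\begin{equation}\label{eq:product}
\bP\big(\kappa_i(x_i)=a_i\text{ for all }i\big)=\prod_{i=1}^n\bP(\kappa_i(x_i)=a_i)+O(q^{-1/2})\gg1 .
\end{equation}
Let $\phi$ be a function of $\kappa_j(x_j)$ and let $\psi$ be a function of the other labels, with $\bE\phi=0$ and $\bE\phi^2=\bE\psi^2=1$. Let $H$ be the event that $\kappa_j(x_j)$ is regular, and let $H'$ be the event that all the other labels are regular. By \eqref{eq:product}, $\phi=O(1)$ on $H$ and $\psi=O(1)$ on $H'$.

By (M3), $H'$ fails with probability $O(q^{-1/2})$ conditionally on any value of $x_j$. So the Cauchy--Schwarz inequality gives $\bE|\phi\psi|(1-1_{H'})\ll q^{-1/4}$. It also gives $\bE|\phi|(1-1_H)\ll q^{-1/4}$, and hence $\bE\phi1_H\ll q^{-1/4}$. Using \eqref{eq:product} once more, we conclude that
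\[
\bE\phi\psi=\bE\phi\psi1_H1_{H'}+O(q^{-1/4})=\bE\phi1_H\cdot\bE\psi1_{H'}+O(q^{-1/4})\ll q^{-1/4}.
\]
The lemma follows. \qed

\section{Proof of Theorems \ref{thm:local}, \ref{thm:global}, and Corollary \ref{cor:smooth}}
In both theorems, (iii) clearly implies (i).

\subsection{Sufficiency of the conditions}
\begin{proof}[Proof of Theorem \ref{thm:local}, (ii)$\Rightarrow$(iii)]
Apply Theorem \ref{thm:mixing} with $\mu=\mu_R^*$ and $f_j=1_{A_j}$. By (M2), $\bE f_j(x_j)=\delta_{A_j}+O(q^{-1/2})$. So $\bfx$ solves \eqref{eq:main} with probability $\prod_j\delta_{A_j}+O(q^{-1/32})$, which is positive if $C$ is large.
\end{proof}

When there are many local factors, the marginals of $\prod_\nu\mu^*_{R_\nu}$ may be far from uniform. Condition (C3) allows us to correct them exactly.

\begin{lemma}\label{lem:uniform}
Assume (C1), (C2), and (C3). For every finite local ring $R$ with $p(R)$ sufficiently large, there is an admissible measure on $V(R)$ under which each $x_j$ is exactly uniform on $R$.
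\end{lemma}
\begin{proof}
We first construct, for each $j$ and each $s\in\Sigma$, a probability measure $\lambda_{j,s}$ on $V(R)$ such that:
\begin{itemize}
\item $x_j$ is uniform on the residue class $s$;
\item for each $i\neq j$, the variable $x_i$ is independent of $x_j$, its reduction avoids $\Sigma$, and its law is constant on residue classes and is $O(1/|R|)$ at each point.
\end{itemize}
For each $j$ and each root $a$ of $D$, the open subgroups $\Gal(\overline{\bQ}/k)$ given by (C3) cover the compact group $\Gal(\overline{\bQ}/\bQ(a))$. So finitely many pairs $(k,W)$ suffice in total. At the generic point of the divisor $Y=\{x_j=a\}\subset W$, we have $dx_j\wedge dx_i\neq0$ for all $i\neq j$. After shrinking $W$, all the maps $(x_j,x_i)\colon W\to\bA^2$ are smooth. We choose models with the same properties over the rings $\mathcal O_k[1/M]$, for a suitable integer $M$.

Let $k_0$ be a Galois number field containing all these fields $k$. Choose a homomorphism $\iota\colon\mathcal O_{k_0}[1/M]\to\overline{\bF}$, and $\sigma\in\Gal(k_0/\bQ)$ with $\iota(\sigma u)=\iota(u)^q$ for all $u$. Since the characteristic is large, $s=\iota(a)$ for a unique root $a$ of $D$, and then $\sigma a=a$. So one of the pairs $(k,W)$ attached to $(j,a)$ has $k$ fixed by $\sigma$. Then $\iota$ maps $\mathcal O_k[1/M]$ into $\bF$. As $p(R)$ is unramified in $k$, this map lifts to $R$, and $W$ becomes a smooth $R$-scheme mapping to $V$.

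Let $\lambda_{j,s}$ be the image of the uniform measure on the points $w\in W(R)$ such that $\bar w\in Y(\bF)$ and $x_i(\bar w)\notin\Sigma$ for all $i\neq j$. We have $|Y(\bF)|\asymp q^{\dim Y}$, while each fibre of $x_i$ on $Y$ has $O(q^{\dim Y-1})$ points. The required properties now follow from Lemma \ref{lem:hensel}.

We look for the desired measure in the form
\[
\mu=\frac1q\sum_{j=1}^n\sum_{s\in\Sigma}\lambda_{j,s}+\Big(1-\frac{n|\Sigma|}{q}\Big)\Big(1+\sum_{j=1}^ng_j(\bar x_j)\Big)\mu_R^* .
\]
Let $\bE^*$ denote expectation under $\mu_{\bF}^*$. The unknowns are functions $g_j\colon\bF\setminus\Sigma\to\mathbb R$ with $\bE^*g_j(x_j)=0$. Every marginal of $\mu$ is constant on residue classes, and it gives mass $1/q$ to each class in $\Sigma$. The other classes have mass $1/q$ if and only if
\begin{equation}\label{eq:linear}
g_i(t)+\sum_{j\neq i}\bE^*[g_j(x_j)\mid x_i=t]=b_i(t)\qquad(1\leq i\leq n,\ t\notin\Sigma),
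\end{equation}
where $b_i$ is defined by
\[
\Big(1-\frac{n|\Sigma|}q\Big)\,\mu_{\bF}^*(x_i=t)\,\big(1+b_i(t)\big)=\frac1q-\frac1q\sum_{j\neq i}\sum_{s\in\Sigma}\lambda_{j,s}(\bar x_i=t).
\]
Summing over $t\notin\Sigma$ gives $\bE^*b_i(x_i)=0$, and \eqref{eq:fibres} gives $b_i\ll q^{-1/2}$.

Write \eqref{eq:linear} as $(I+T)g=b$, on the space of $n$-tuples of functions of mean zero. We have $\|Tg\|_\infty\ll\|g\|_1$ by \eqref{eq:fibres}. We also have $\|Tg\|_1\ll q^{-1/32}\|g\|_\infty$, by Theorem \ref{thm:mixing} for the ring $\bF$ and duality. So, in the supremum norm, $T$ has norm $O(1)$ and $T^2$ has norm at most $1/2$. Hence $g=(I-T)(I-T^2)^{-1}b$ solves \eqref{eq:linear}, and $\|g\|_\infty\ll q^{-1/2}$.

Thus $\mu$ is a probability measure with uniform marginals, and it satisfies (M1) and (M2). If $\bar t\in\Sigma$, then (M3) follows from the properties of $\lambda_{j,\bar t}$. If $\bar t\notin\Sigma$, then the first sum in the definition of $\mu$ gives mass $O(1/(q|R|))$ to the event $x_j=t$, and (M3) follows from the same property of $\mu_R^*$.
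\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}, (ii)$\Rightarrow$(iii)]
Write $R$ as a product of local rings, and use the measure from Lemma \ref{lem:uniform} in each factor. Each $x_j$ is then uniform on $R$. By Theorem \ref{thm:mixing}, $\bfx$ solves \eqref{eq:main} with probability $\prod_j\delta_{A_j}+O(q(R)^{-1/32})$.
\end{proof}

\subsection{Necessity of the conditions}
\begin{proof}[Proof of Theorem \ref{thm:local}, (i)$\Rightarrow$(ii)]
If (C1) or (C2) fails over $\bC$, it fails over $\overline{\bQ}$. Below, $p$ is a large prime that splits completely in a number field over which all the objects involved are defined. There are infinitely many such primes.

Suppose that (C2) fails. We may assume that each $u_j$ is either non-constant or zero. If $u_j=0$, put $A_j=\bF_p$. Otherwise, let $A_j$ be the set of $t$ such that $u_j(t)$ is defined and is congruent to an integer in $(0,p/n)$. By Weil's bound for exponential sums with rational functions, this set has density $1/n+o(1)$. The sum $\sum_j u_j(x_j)$ does not vanish on $\prod_j A_j$, so \eqref{eq:main} has no solution.

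Suppose that (C1) fails. By \eqref{eq:galois}, there are connected \'etale Galois covers $C_j\to\bA^1\setminus S_j$, with $S_j$ finite and with groups $\Gamma_j$, such that
\[
\widetilde V:=V'\times_{\bA^n}(C_1\times\cdots\times C_n)
\]
is reducible. Here $V'$ is the set of normal points of $V$ with $x_j\notin S_j$ for all $j$. Since $\widetilde V$ is \'etale over $V'$, it is normal, so its irreducible components are disjoint. The group $\prod_j\Gamma_j$ permutes them transitively. By Jordan's theorem, some element $\gamma=(\gamma_j)$ fixes none of them.

Let $A_j$ be the set of $t\in\bF_p\setminus S_j$ lying below a point $c\in C_j(\overline{\bF}_p)$ with $\mathrm{Frob}(c)=\gamma_jc$. Lemma \ref{lem:LW}, applied to a twist of $C_j$, gives $\delta_{A_j}\geq1/(2|\Gamma_j|)$. A point of $V'(\bF_p)\cap\prod_j A_j$ would lift to a point $v\in\widetilde V$ with $\mathrm{Frob}(v)=\gamma v$. Frobenius preserves each component, so $\gamma$ would fix the component of $v$. Thus \eqref{eq:main} has no solution on $V'$, which finishes the proof if $V$ is normal.

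If $n=3$, the remaining solutions lie on a fixed variety of dimension at most one. Delete from each $A_j$ the $O(1)$ values taken by $x_j$ on those of its components where $x_j$ is constant. Each element of $A_1$ now occurs in $O(1)$ solutions. Replace $A_1$ by a subset of sufficiently small fixed density, and delete from $A_2$ all elements that still occur in a solution. The resulting sets have density $\gg1$ and contain no solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}, (i)$\Rightarrow$(ii)]
Conditions (C1) and (C2) follow from Theorem \ref{thm:local}. Suppose that (C3) fails for $(j,a,\sigma)$.

Take a resolution of singularities of $V$ over $\bQ$, and repeat this on the closed set above which it is not an isomorphism. The disjoint union of the varieties obtained is a smooth $\bQ$-scheme $W$, proper over $V$, such that $W(\bQ_p)\to V(\bQ_p)$ is onto for all $p$. Fix an integral model. By properness, $W(\bZ_p)\to V(\bZ_p)$ is onto for all large $p$.

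Let $Y=\{x_j=a,\ dx_j\neq0\}\subset W$. This is smooth over $\bQ(a)$, so its geometric components $Y_1,\ldots,Y_m$ are disjoint. Suppose that $\sigma$ fixes $Y_c$. Then $Y_c$ is defined over a number field fixed by $\sigma$, and it is the whole divisor $\{x_j=a\}$ in an open subvariety of $W$. Since (C3) fails, some $x_i$ with $i\neq j$ takes a constant value $e_c$ on $Y_c$. This value is fixed by $\sigma$.

Let $k_0$ be a Galois number field containing $a$ over which all $Y_c$ are defined. By Chebotarev's theorem, a set $\mathcal P$ of primes of positive density have a prime of $k_0$ above them with Frobenius $\sigma|_{k_0}$. For large $p\in\mathcal P$, we use this prime to regard $a$ and the $e_c$ as elements of $\bZ_p$. Let $E_p$ be the set of residues of the $e_c$, so that $|E_p|\leq m$. We claim that every $\bfx\in V(\bZ_p)$ satisfies
\begin{equation}\label{eq:force}
\operatorname{ord}_p(x_j-a)=1\quad\Longrightarrow\quad x_i\bmod p\in E_p\ \text{ for some }i\neq j .
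\end{equation}
Assume that $\operatorname{ord}_p(x_j-a)=1$, and lift $\bfx$ to $w\in W(\bZ_p)$. The closed set $\{x_j=a,\ dx_j=0\}$ is a finite union of smooth locally closed subvarieties over $\bQ(a)$. If $dx_j$ vanished at $\bar w$, then, for $p$ large, $\bar w$ would lift to a $\bZ_p$-point of one of them. Taylor's formula at that point would give $x_j(w)\equiv a\pmod{p^2}$. Hence $\bar w\in Y(\bF_p)$. It lies on the reduction of exactly one $Y_c$, which is then fixed by Frobenius. This proves \eqref{eq:force}.

By compactness of $\bZ_p^n$, there is $r_p\geq2$ such that \eqref{eq:force} holds for all solutions of $F\equiv0\pmod{p^{r_p}}$. Given a large $L$, choose a finite set of primes $p\in\mathcal P$, all larger than $L$, with $1\leq\sum1/p\leq2$. Put $N=\prod p^{r_p}$ and
\begin{align*}
A_j&=\{t\in\bZ/N\bZ:\ \operatorname{ord}_p(t-a)=1\text{ for some }p\mid N\},\\
A_i&=\{t\in\bZ/N\bZ:\ t\bmod p\notin E_p\text{ for all }p\mid N\}\qquad(i\neq j).
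\end{align*}
Then $\delta_{A_j}\geq1/2$ and $\delta_{A_i}\geq e^{-4m}$. By \eqref{eq:force}, equation \eqref{eq:main} has no solution. Since $L$ is arbitrary, $F$ is not robust modulo all integers.
\end{proof}

\subsection{Smooth hypersurfaces}
The following lemma gives a convenient way to verify (C1).

\begin{lemma}\label{lem:criterion}
Suppose that each $\bC(x_j)$ is algebraically closed in $K$. Suppose also that, for all $j$ and all $a\in\overline{\bQ}$, the polynomial $F|_{x_j=a}$ has an irreducible factor of multiplicity one which is not proportional to any $x_i-b$. Then (C1) holds, and in any relation $\sum_j u_j(x_j)=0$ on $V$ with $u_j\in\bC(t)$, all $u_j$ are polynomials.
\end{lemma}
\begin{proof}
For transcendental $a$, the polynomial $F|_{x_j=a}$ is irreducible by the first hypothesis, and it involves all the other variables. So, for every $j$ and every $a\in\bC$, there is a discrete valuation $v$ of $K$, with value group $\bZ$, such that $v(x_j-a)=1$ and $v$ is trivial on $\bC(x_i)$ for all $i\neq j$. Applying $v$ to a relation shows that $u_j$ has no pole at $a$.

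Let $L_j/\bC(x_j)$ be Galois with group $\Gamma_j$, and let $\Gamma=\Gal(KL_1\cdots L_n/K)\leq\prod_j\Gamma_j$. By the first hypothesis, $\Gamma$ projects onto each $\Gamma_j$, so $\Gamma\cap\Gamma_j$ is normal in $\Gamma_j$. An inertia group above $v$ acts trivially on $L_i$ for $i\neq j$, and it maps onto an inertia group of $L_j$ above $a$. Therefore the fixed field of $\Gamma\cap\Gamma_j$ in $L_j$ is unramified above every point of $\bC$. Since $\bC$ is simply connected, $\Gamma\cap\Gamma_j=\Gamma_j$. This proves \eqref{eq:galois}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Suppose that $F$ is robust modulo all integers. Then (a) follows from (C2). In the proof that (C3) is necessary, we may take $W=V$. The components $Y_c$ then correspond to the factors of $F|_{x_j=a}$ of multiplicity one, so that proof gives (b).

Conversely, assume (a) and (b). Then (C3) holds, with $W$ an open subset of $V$. By Lemma \ref{lem:criterion} and Theorem \ref{thm:global}, it remains to show that $\bC(x_j)$ is algebraically closed in $K$. If it is not, some $\theta\in\bQ(V)$ is algebraic of degree at least two over $\bQ(x_j)$. For all but finitely many $a$, the function $\theta$ is constant on each component of $V\cap\{x_j=a\}$, and its value there is a root of the specialized minimal polynomial. By Hilbert's irreducibility theorem, we can choose such an $a\in\bQ$ for which this polynomial is irreducible. By Jordan's theorem, some $\sigma$ moves all its roots. Then $\sigma$ moves every component, contrary to (b).
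\end{proof}

\section{Sharpness examples}
The examples below illustrate the three obstructions and the size of the density threshold.

\begin{example}
The equation $x_1+x_2=x_3$ satisfies (C1) by Lemma \ref{lem:criterion}, and it satisfies (C3), but it fails (C2). The equation $x_1x_2=x_3$ fails (C1), as one sees by taking $G_j=y^2-x$ for all $j$.
\end{example}

\begin{example}
Let $F=x^2+y^2+z^2-xyz-m$ with $m\in\bZ\setminus\{0,4\}$, so that $V$ is smooth. The fibre $x=a$ is the conic
\[
y^2-ayz+z^2=m-a^2 .
\]
It is irreducible unless $a^2\in\{4,m\}$. In those cases, it consists of two distinct lines, neither of them parallel to an axis, and each has field of definition $\bQ(a,\sqrt{m-4})$. By symmetry and Lemma \ref{lem:criterion}, (C1) holds.

The involution $z\mapsto z'=xy-z$ preserves $V$. Since $z+z'=xy$ and $zz'=x^2+y^2-m$, the functions $z$ and $z'$ are algebraically independent. A relation $u_1(x)+u_2(y)+u_3(z)=0$ gives $u_3(z)=u_3(z')$, so $u_3$ is constant. By symmetry, (C2) holds.

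By Theorem \ref{thm:local}, this equation is solvable in all subsets of $\bZ/p^r\bZ$ whose densities have product at least $Cp^{-1/32}$. On the other hand, the fibres $a=\pm2$ show that condition (b) of Corollary \ref{cor:smooth} holds only if $m-4$ is a square, and then it holds for all fibres. So $F$ is robust modulo all integers exactly when $m-4$ is a square. In particular, (C3) cannot be omitted from Theorem \ref{thm:global}.
\end{example}

\begin{example}
S\'ark\"ozy's equation $x_1+x_2=x_3x_4$ satisfies the conditions of Corollary \ref{cor:smooth}. Let $p\geq3$ be the least prime factor of $N$. Let $A_1=A_2$ consist of the residues congruent modulo $p$ to an integer in $(0,p/2)$, let $A_3$ consist of the multiples of $p$, and let $A_4=\bZ/N\bZ$. There is no solution, and the product of the densities is $\gg1/p$. So the threshold in Theorems \ref{thm:local} and \ref{thm:global} cannot in general be smaller than a constant times $q(R)^{-1}$.
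\end{example}

\end{document}
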